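\documentclass[11pt,a4paper]{amsart}
\usepackage{amsthm, amssymb, amsmath, a4wide}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\DeclareMathOperator{\cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lc}{Lc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\proj}{Proj}
\DeclareMathOperator{\sing}{Sing}
\newcommand{\aff}{\mathbb{A}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\fbar}{\overline{\mathbb{F}}_p}
\newcommand{\sheaf}{\mathcal{O}}
\newcommand{\scrA}{\mathcal{A}}
\newcommand{\sm}{\mathrm{sm}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proclaim}{Claim}[thm]
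\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\newtheorem{question}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\title{Mori dream models of algebraic varieties and curves with one place at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every algebraic variety over $\fbar$ is birational to a Mori dream space, and in fact to a normal projective variety whose divisor class group has rank one. It is also birational to the total space of a family of curves with one place at infinity over an affine space, with torsion class group. As a consequence, the Birch and Swinnerton-Dyer conjecture over global function fields and the Tate conjecture for surfaces over finite fields reduce to the case of Jacobians over $\ff_q(u)$ with finitely many rational points. Over $\cc$ the opposite happens: in every dimension at least two there are simply connected projective manifolds which are not even rationally dominated by a Mori dream space.
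\end{abstract}

\maketitle

\section{Introduction}
Curves with one place at infinity are a source of Mori dream spaces which does not depend on any positivity of the anticanonical class. Such a plane curve and a multiple of the line at infinity span a pencil, and the cone of curves of the surface which resolves it was determined in \cite{cpr}. The Cox rings of these surfaces were studied in \cite{gm}. Mondal \cite{mondal} proved finite generation, with explicit generators, for all compactifications of $\cc^2$ whose boundary valuations have polynomial key forms; see \cite{gmmp} for recent work in the same direction. These results concern particular models of one function field. In this article we let the function field vary.

\begin{question} \label{question}
Which varieties are birational to a Mori dream space?
\end{question}

In other words, which birational classes contain a model on which the minimal model program runs for every divisor? The problem is raised in this form in the introduction of \cite{krylov}. Earlier work has dealt with models satisfying a condition on the canonical class. Cascini and Gongyo \cite[Question 5.2]{cg} asked if every rationally connected variety is birational to a variety of Fano type. Krylov \cite{krylov} showed that this is false, and Koll\'ar \cite{kollar} ruled out Calabi--Yau pairs as well. For Question \ref{question} itself there is one evident necessary condition: the group $\Pic^0$ of a smooth projective model has to be torsion. Over $\cc$ this says that the irregularity vanishes. Over $\fbar$ it is no condition at all, and we show that there the answer is ``all of them''.

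\begin{thm} \label{main-thm}
Every variety of positive dimension over $\fbar$ is birational to a normal projective variety $Y$ with $\cl(Y) \otimes \qq \cong \qq$. In particular, it is birational to a Mori dream space of Picard number one.
\end{thm}

Note that the statement is about the group of all Weil divisors, and that there is no restriction on the dimension, the Kodaira dimension or the Albanese variety. To our knowledge it is new even for surfaces. The singularities of $Y$ are in general far from log terminal. From Theorem \ref{main-thm} we deduce that over $\fbar$ every birational class is swept out by curves with one place at infinity, much as $\cc^2$ is swept out by the pencils above.

\begin{thm} \label{one-place-thm}
Let $X$ be a variety of dimension $n \geq 2$ over $k := \fbar$, and set $K := k(u_1, \ldots, u_{n-1})$.
\begin{enumerate}
\item \label{jacobian-assertion} The function field of $X$ is $k$-isomorphic to that of a smooth projective geometrically connected curve over $K$ which has a $K$-point, and whose Jacobian has only torsion points over $K$.
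\item \label{family-assertion} $X$ is birational to a normal affine variety with torsion class group which admits a flat morphism to $\aff^{n-1}$ all of whose closed fibres are integral curves with one place at infinity. These curves have the same semigroup of pole orders.
\end{enumerate}
\end{thm}

Recall that the Birch and Swinnerton-Dyer conjecture (BSD) for an abelian variety $J$ over a global field predicts that $\ord_{s=1} L(J,s)$ is the Mordell--Weil rank of $J$. Over function fields, Theorem \ref{one-place-thm} reduces it to algebraic rank zero.

\begin{cor} \label{bsd-cor}
For each prime $p$ the following are equivalent:
\begin{enumerate}
\item \label{rank-zero} $L(J,1) \neq 0$ whenever $q$ is a power of $p$, $J$ is the Jacobian of a smooth projective geometrically connected curve over $\ff_q(u)$ with a rational point, and $J(\ff_q(u))$ is finite.
\item \label{tate} The Tate conjecture holds for all smooth projective surfaces over finite fields of characteristic $p$.
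\item \label{bsd} BSD holds for all abelian varieties over global fields of characteristic $p$.
\end{enumerate}
\end{cor}

Over $\cc$ the vanishing of the irregularity turns out not to suffice. There is a further obstruction in the Chow group of zero-cycles (Proposition \ref{obstruction}), and it leads to the following.

\begin{thm} \label{complex-thm}
Let $S \subseteq (\pp^1_\cc)^3$ be a very general surface of tridegree $(m,m,m)$, $m \gg 0$. Then every rational map from a Mori dream space to $S$ is constant. In particular, for $n \geq 2$ the simply connected manifold $S \times \pp^{n-2}$ is not rationally dominated by any Mori dream space.
\end{thm}

We prove Theorem \ref{main-thm} by lowering the rank of the class group step by step. On a surface one takes two ample curves with independent classes which meet at a single point, separates them by one weighted blow-up, and contracts both. The ingredients of this step are classical: over $\fbar$ each point of a curve is cut out by an ample divisor (see e.g.\ \cite{wk}), and negative definite curves can be contracted \cite{artin, keel}. In higher dimensions one would need to know that certain nef divisors which are not big are semiample, and this can fail over $\fbar$ \cite{totaro}.

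Instead we sweep out the variety by surfaces which all contain the \emph{same} two curves. The generic surface is defined over a function field, but the two curves are constant, and this is enough to carry out the step on it. The outcome is a semidegree with finitely generated semigroup. We spread it out over the base so that all fibres stay irreducible, and then compactify with a single divisor at infinity. For this last part we use toric degenerations attached to valuations, as in \cite{anderson, km}, and compactifications defined by semidegrees, as in \cite{mondal-completions}.

The article is organized as follows. Section \ref{backtion} fixes terminology, and the appendix (Section \ref{appendix}) contains two lemmas which produce sections of line bundles. In Section \ref{classection} we introduce the class $\scrA$ of models within which the induction takes place. Section \ref{surfacection} constructs the semidegree on the generic surface, and Section \ref{spreadection} spreads it out. Theorems \ref{main-thm} and \ref{one-place-thm} and Corollary \ref{bsd-cor} are proved in Section \ref{mainection}, and Theorem \ref{complex-thm} in Section \ref{complexection}.

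\section{Background} \label{backtion}
\subsection{Class groups and Mori dream spaces}
Varieties are integral. For a normal projective variety $X$ we write $X_\sm$ for the smooth locus, $\cl(X)_\qq := \cl(X) \otimes \qq$, and $\rho(X) := \dim_\qq \cl(X)_\qq$. Following \cite{hk}, $X$ is a \emph{Mori dream space} if it is $\qq$-factorial, $\Pic(X)_\qq = N^1(X)_\qq$, and the ring $\bigoplus_{\vec m \in \zz^\rho} H^0(X, \sheaf(\sum m_i\Delta_i))$ is finitely generated for Cartier divisors $\Delta_1, \ldots, \Delta_\rho$ which form a basis of $\Pic(X)_\qq$. If $\rho(X) = 1$, then $X$ is a Mori dream space, since one can take $\Delta_1$ ample.

Except in Section \ref{complexection}, we work over $k := \fbar$. Every $k$-point of a group scheme of finite type over $k$ has finite order. Hence line bundles of degree zero on integral projective curves over $k$ are torsion, and so are numerically trivial line bundles on smooth projective varieties. We use Bertini's theorems on smoothness and irreducibility \cite{jouanolou} only for linear systems which define immersions. We also need the following lemma of Nagata.

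\begin{lemma} \label{nagata}
Let $R$ be a Noetherian domain and $R'$ be its localization at a multiplicative set generated by prime elements. If $R'$ is normal, then $R$ is normal and $\cl(R) \cong \cl(R')$.
\end{lemma}

\begin{proof}
$R$ is the intersection of $R'$ and the discrete valuation rings $R_{(\pi)}$, where $\pi$ runs over the given prime elements. The height one primes which disappear in $R'$ are the principal ideals $(\pi)$.
\end{proof}

\subsection{Monomial semidegrees}
We order $\zz^r$ lexicographically.

\begin{defn} \label{semidefn}
Let $B$ be a domain containing a field $K$, and $F$ be its field of fractions. A \emph{monomial semidegree} on $B$ is a homomorphism $\delta: F^* \to \zz^r$, extended by $\delta(0) := -\infty$, such that
\begin{enumerate}
\item $\delta(K^*) = 0$ and $\delta(f+g) \leq \max\{\delta(f), \delta(g)\}$,
\item there is a homomorphism $\lc: F^* \to K^*$ which is the identity on $K^*$, such that $\delta(f - g) < \delta(f)$ whenever $\delta(f) = \delta(g)$ and $\lc(f) = \lc(g)$,
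\item \label{semigroup-property} the semigroup $\Gamma := \delta(B \setminus \{0\})$ is finitely generated, and its non-zero elements have positive first coordinate.
\end{enumerate}
\end{defn}

By \eqref{semigroup-property}, each element of $\Gamma$ has only finitely many predecessors in $\Gamma$. Consequently, if we pick for each $\gamma \in \Gamma$ one element of $B$ with value $\gamma$, we get a $K$-basis of $B$. We write $\chi^\gamma$ for the monomials in the semigroup ring of $\Gamma$.

\begin{example} \label{curve-example}
Let $P$ be a $K$-point of a smooth projective geometrically connected curve $C$ over $K$. The order of pole at $P$ is a monomial semidegree on $\sheaf(C \setminus \{P\})$, and $\Gamma$ is the Weierstrass semigroup of $P$.
\end{example}

\section{Varieties admitting an intersection form on the class group} \label{classection}
Our inductive step does not preserve $\qq$-factoriality, so we work with a weaker property. Let $X$ be a normal projective variety of dimension $n \geq 2$ with $\rho(X) < \infty$, and $H$ be an ample Cartier divisor on $X$. Let $X^\circ \supseteq X_\sm$ be the set of points at which every Weil divisor of $X$ is $\qq$-Cartier. It is open, since $\rho(X)$ is finite. An \emph{$H$-surface} is an integral surface in $X$ which is set-theoretically the intersection of $n-2$ effective divisors, each linearly equivalent to a positive multiple of $H$. An $H$-surface meets every closed subset of dimension at least $n-2$. It follows that $X^\circ$ contains an $H$-surface iff $X \setminus X^\circ$ has codimension at least $3$.

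Assume that this is the case. Given $\Delta, \Delta' \in \cl(X)_\qq$, suitable multiples of them are Cartier on $X^\circ$. These extend to Cartier divisors on a blow-up $\pi: X' \to X$ which is an isomorphism over $X^\circ$, and we set
\[ (\Delta, \Delta')_H := \Delta \cdot \Delta' \cdot (\pi^*H)^{n-2}. \]
For each $H$-surface $S \subseteq X^\circ$, the class $(\pi^*H)^{n-2}$ is represented by a positive multiple of $S$. So the form $(\cdot, \cdot)_H$ is independent of the choices, and it is a positive multiple of the intersection form computed on $S$. The Hodge index theorem on a resolution of $S$ then gives:
\begin{equation} \label{hodge}
\parbox{.8\textwidth}{if $(\Delta, H)_H = 0$, then $(\Delta, \Delta)_H \leq 0$, with equality iff $\Delta|_S$ is numerically trivial.}
\end{equation}

\begin{defn} \label{classdefn}
We denote by $\scrA$ the collection of pairs $(X,H)$ as above such that $X^\circ$ contains an $H$-surface, and the only $\Delta \in \cl(X)_\qq$ with $(\Delta, H)_H = (\Delta, \Delta)_H = 0$ is $\Delta = 0$.
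\end{defn}

\begin{prop} \label{start}
Every variety of dimension $n \geq 2$ over $k$ is birational to some $X$ with $(X,H) \in \scrA$.
\end{prop}

\begin{proof}
Let $F$ be the function field. By de Jong's theorem \cite[Theorem 7.3]{dejong} there is a smooth projective variety $X_1$ with an action of a finite group $G$ such that $k(X_1)^G$ is a finite purely inseparable extension of $F$. Let $X_2 := X_1/G$, and pick a power $q$ of $p$ with $k(X_2)^q \subseteq F$. The Frobenius image of $X_2$, with structure sheaf $\sheaf_{X_2}^q$, is a projective variety. Let $X$ be its normalization in $F$. Then there is a finite surjective morphism $\phi: X_1 \to X_2 \to X$.

For each Weil divisor $\Delta$ on $X$ the pullback $\phi^*\Delta$ is Cartier, and its norm is the Cartier divisor $\deg(\phi)\Delta$. Hence $X^\circ = X$, and $\phi^*$ embeds $\cl(X)_\qq$ into the finite dimensional space $\Pic(X_1)_\qq = N^1(X_1)_\qq$. Let $H$ be any ample Cartier divisor on $X$. If $(\Delta, H)_H = (\Delta, \Delta)_H = 0$, then the Hodge index theorem on $X_1$, applied with the ample divisor $\phi^*H$, shows that $\phi^*\Delta$ is numerically trivial. So $\Delta = 0$ in $\cl(X)_\qq$.
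\end{proof}

The next proposition provides the two curves mentioned in the introduction. We write $V(\cdot)$ for the zero scheme of a collection of sections.

\begin{prop} \label{two-curves}
Let $(X,H) \in \scrA$ with $\rho(X) \geq 2$, and set $d := \dim X - 2$. There are prime divisors $D_1, D_2$ on $X$, positive integers $r_j$ and sections $s_j$ of $\sheaf(r_j(D_1 + D_2))$, $1 \leq j \leq d$, with the following properties.
\begin{enumerate}
\item $D_1, D_2$ are Cartier on $X^\circ$ and linearly independent in $\cl(X)_\qq$. Their sum is an ample Cartier divisor, which is linearly equivalent to a multiple of $H$ if $d > 0$.
\item The schemes $C_i := D_i \cap V(s_1, \ldots, s_d)$ are smooth irreducible curves contained in $X_\sm$, and they meet at exactly one point $P$.
\item \label{window} With $c_{ij} := D_i \cdot C_j$ we have $c_{11} > 0$, and there is an integer $\tau$ such that
\[ c_{12} \leq \tau, \qquad c_{22} < \tau, \qquad \tau c_{11} < c_{12}^2. \]
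\end{enumerate}
\end{prop}

\begin{proof}
Pick a Weil divisor $\Delta$ which is Cartier on $X^\circ$, non-zero in $\cl(X)_\qq$, and satisfies $(\Delta,H)_H = 0$. By \eqref{hodge} and Definition \ref{classdefn}, $(\Delta, \Delta)_H < 0$. Pick $m$ such that $mH$ is very ample and each of the sheaves $\sheaf(mH \pm \Delta)$ is the tensor product of a globally generated sheaf and a very ample line bundle. Then both systems $|mH \pm \Delta|$ define immersions of $X^\circ$.

At first assume $d = 0$, so that $X^\circ = X$. Let $D_1 \in |mH|$ be general and $P \in D_1$. Apply Lemma \ref{one-point-lemma} with $L := \sheaf(mH + \Delta)$, $W := D_1$, $\Sigma := \sing X$ and the surface $X_\sm$. For arbitrarily large $r$ we get a smooth curve $D_2 \in |r(mH + \Delta)|$ in $X_\sm$ which meets $D_1$ only at $P$. It is ample, hence connected. We have
\[ c_{11} = m^2H^2, \qquad c_{12} = rm^2H^2, \qquad c_{22} = r^2(m^2H^2 + \Delta^2) > 0. \]
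Therefore $c_{12}^2 - c_{11}c_{22} = -r^2m^2H^2\Delta^2$, and $\tau := c_{22} + 1$ satisfies \eqref{window} when $r$ is large.

Now assume $d \geq 1$. Pick general $D_1 \in |mH + \Delta|$ and $D_2 \in |mH - \Delta|$, and general sections $s_1, \ldots, s_{d-1}$ of $L := \sheaf(2mH)$. Let $T := V(s_1, \ldots, s_{d-1})$, which is a threefold. By Bertini's theorems the $D_i$ are prime, each $F_i := D_i \cap T \cap X_\sm$ is a smooth irreducible surface, and $F_1 \cap F_2$ is a smooth irreducible curve. Let $W$ be the closure of this curve and $P \in F_1 \cap F_2$. The set
\[ \Sigma := (T \setminus X^\circ) \cup \big((D_1 \cup D_2) \cap T \cap \sing X\big) \]
is finite. Indeed, $T \setminus X^\circ$ is finite, $T \cap \sing X$ has dimension at most one, and the systems $|mH \pm \Delta|$ have no base points in $X^\circ$.

Lemma \ref{one-point-lemma} gives a section $s_d$ of a power of $L$ which vanishes on $W \cup \Sigma$ only at $P$ and cuts a smooth curve on each $F_i$. Since $C_i$ misses $\Sigma$, it lies in $F_i$ and is smooth. It is an ample divisor on the closure of $F_i$, hence connected. Moreover $C_1 \cap C_2 = \{P\}$. Finally $V(s_1, \ldots, s_d) \subseteq X^\circ$, so the matrix $(c_{ij})$ is a positive multiple of the matrix of the $(D_i,D_j)_H$. Since
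\[ (D_i,D_i)_H = m^2(H,H)_H + (\Delta,\Delta)_H < m^2(H,H)_H - (\Delta,\Delta)_H = (D_1,D_2)_H \]
and $D_1$ is very ample on $C_1$, we have $0 < c_{11} = c_{22} < c_{12}$. So $\tau := c_{12}$ satisfies \eqref{window}.
\end{proof}

\section{The semidegree associated with two curves meeting at one point} \label{surfacection}

\setcounter{thm}{-1}
\begin{notation} \label{surface-set-up}
In this section $K$ is any field containing $k$, and $S$ is a normal projective surface over $K$. Let $C_1, C_2$ be smooth geometrically irreducible curves in the smooth locus of $S$ which meet only at a $K$-point $P$. Set $e := C_1 \cdot C_2$. We assume that $C_1 + C_2$ is ample, that $C_1^2 > 0$, and that there is an integer $\tau$ with
\begin{equation} \label{tau}
e \leq \tau, \qquad C_2^2 < \tau, \qquad \tau C_1^2 < e^2.
\end{equation}
A Cartier divisor $\Delta$ on $S$ is \emph{torsion at infinity} if for $i = 1,2$ the class of $\Delta|_{C_i}$ in $\Pic(C_i)_\qq$ is a multiple of $P$. We assume that $C_1$ and $C_2$ are torsion at infinity. Let $B$ be the coordinate ring of the affine surface $S \setminus (C_1 \cup C_2)$.
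\end{notation}

\begin{thm} \label{semidegree-thm}
There is a monomial semidegree $\delta$ on $B$ with values in $\zz^2$, whose semigroup spans a two dimensional cone $\sigma$, with the following property. For each $\Delta$ which is torsion at infinity and each of the two edges of $\sigma$, there are $f \in B$ and a divisor $G$ on $\spec B$ such that
\begin{enumerate}
\item $\delta(f)$ is a non-zero point of that edge,
\item $0 \leq G \leq \dv(f)$, and the class of $G$ in $\cl(B)$ is a positive multiple of that of $\Delta$.
\end{enumerate}
\end{thm}

\begin{proof}
Pick regular parameters $x,y$ at $P$ such that $C_2 = \{y = 0\}$. By \eqref{tau} we have $e \geq 2$, so that $C_1$ has a local equation $y = vx^e$ with $v$ a unit. Let $\pi: \tilde S \to S$ be the blow-up of the ideal $(y, x^\tau)$ at $P$, and set $\eta := y/x^\tau$. The reduced exceptional curve $E$ is $\pp^1_K$ with coordinate $\eta$. At the points of $E$ with $\eta \neq \infty$, the surface $\tilde S$ is regular and $x$ is a local equation of $E$. At $\eta = \infty$ it has the normal singularity $x^\tau = y\eta^{-1}$. The divisor $\tau E$ is Cartier, and the strict transforms $\tilde C_i \cong C_i$ satisfy
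\[ \pi^*C_1 = \tilde C_1 + eE, \qquad \pi^*C_2 = \tilde C_2 + \tau E. \]
The curve $\tilde C_2$ meets $E$ only at $\eta = 0$, transversally. The curve $\tilde C_1$ meets $E$ only at $\eta = v(P)$ if $\tau = e$, and only at $\eta = \infty$ if $\tau > e$. Hence $\tilde C_1 \cap \tilde C_2 = \emptyset$, $E^2 = -1/\tau$, and by \eqref{tau},
\[ \tilde C_1^2 = C_1^2 - e^2/\tau < 0, \qquad \tilde C_2^2 = C_2^2 - \tau < 0. \]
We call $E \cup \tilde C_1 \cup \tilde C_2$ the boundary; its complement is $\spec B$. Define
\[ M := E + \alpha_1 \tilde C_1 + \alpha_2 \tilde C_2, \quad \text{where} \quad \alpha_i := -(E \cdot \tilde C_i)/\tilde C_i^2 > 0. \]
The classes $M, \tilde C_1, \tilde C_2$ are mutually orthogonal, and their span contains $\pi^*C_1$, which has positive square. Therefore $\mu := M \cdot E = M^2$ is positive.

For small rational $\epsilon > 0$, the divisor $M' := M - \epsilon(\tilde C_1 + \tilde C_2)$ is effective, its support is the boundary, and it has positive degree on the three boundary curves. Every other complete curve meets the boundary, so $M'$ is ample by the Nakai--Moishezon criterion. Set $D := M - M'/2$. Then
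\begin{equation} \label{ample}
\text{$D$ is effective, its support is the boundary, and $M - D$ is ample.}
\end{equation}

Pick distinct $K$-points $Q_0, Q_1 \in E \setminus (\tilde C_1 \cup \tilde C_2)$ at which $\eta$ is finite. For a non-zero rational function $f$ let $a := -\ord_E(f)$. Expand $(x^af)|_E \in K(\eta)^*$ in powers of $\eta - \eta(Q_0)$, and let $b$ be the exponent and $\lc(f)$ be the coefficient of the lowest term. Then
\[ \delta(f) := (a, -b) \]
has the first two properties in Definition \ref{semidefn}. Set $G_f := \dv(f) + aM$, a $\qq$-divisor on $\tilde S$ in which $E$ does not appear.

\begin{proclaim} \label{cone-claim}
If $f \in B \setminus \{0\}$, then $G_f$ is effective and $0 \leq b \leq \mu a$. Moreover, $b = 0$ if $G_f$ misses $Q_0$, and $b = \mu a$ if $G_f$ meets $E$ only at $Q_0$.
\end{proclaim}

\begin{proof}
Write $G_f = G' + \beta_1\tilde C_1 + \beta_2 \tilde C_2$, where $G'$ is effective and has no boundary component. Then $0 = G_f \cdot \tilde C_i = G' \cdot \tilde C_i + \beta_i \tilde C_i^2$, so that $\beta_i \geq 0$. Near $Q_0$ we have $G_f = \dv(x^af)$. Hence $b$ is the contribution of $Q_0$ to $G_f \cdot E = \mu a$, and the contributions of all points are non-negative.
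\end{proof}

So $\Gamma := \delta(B \setminus \{0\})$ lies in the cone $\sigma := \{(a,-b): 0 \leq b \leq \mu a\}$.

\begin{proclaim} \label{edge-claim}
Let $\Delta$ be torsion at infinity and $Q \in \{Q_0, Q_1\}$. There are effective divisors $G_+, G_-$ on $\tilde S$ which meet the boundary only at $Q$, such that $G_+ + G_-$ is linearly equivalent to a positive multiple of $M$, and the class of $G_+$ in $\cl(B)$ is a positive multiple of that of $\Delta$.
\end{proclaim}

\begin{proof}
Add to $\pi^*\Delta$ a rational combination of $\tilde C_1, \tilde C_2$ so that the resulting divisor $\tilde \Delta$ is orthogonal to both curves. By \eqref{ample}, for large $j$ both $j(M-D) \pm \tilde\Delta$ are ample and both $(jM \pm \tilde \Delta) \cdot E$ are positive. For a sufficiently divisible $l > 0$, the divisors $N_\pm := l(jM \pm \tilde\Delta)$ and $ljD$ are Cartier, and $N_\pm - ljD$ are ample.

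The restrictions of $\pi^*\Delta$, $\pi^*C_1$, $\pi^*C_2$ and $E$ to $\tilde C_i \cong C_i$ are multiples of $P$ in $\Pic(C_i)_\qq$. Hence so are the restrictions of $N_\pm$. These have degree zero, so after increasing $l$ we may assume that $\sheaf(N_\pm)$ is trivial on each $\tilde C_i$.

Pick a section of $\sheaf(N_\pm)$ on $E \cong \pp^1_K$ which vanishes only at $Q$. Pick nowhere vanishing sections on $\tilde C_1$ and $\tilde C_2$, and scale them to agree with the first section at the $K$-points $\tilde C_i \cap E$. By Lemma \ref{frobenius-lemma}, for a large power $q$ of $p$ the $q$-th powers of these sections extend to a section of $\sheaf(qN_\pm)$ on $\tilde S$. Let $G_\pm$ be its divisor.
\end{proof}

In the situation of Claim \ref{edge-claim}, write $G_+ + G_- = \dv(f) + aM$ with $a > 0$. Then $f \in B$, $a = -\ord_E(f)$ and $G_f = G_+ + G_-$. By Claim \ref{cone-claim}, $\delta(f) = (a, -\mu a)$ if $Q = Q_0$, and $\delta(f) = (a,0)$ if $Q = Q_1$. So $f$ and $G := G_+|_{\spec B}$ have the required properties.

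Taking $\Delta = 0$, we see that $\Gamma$ has non-zero elements $\gamma_0, \gamma_1$ on the two edges of $\sigma$. The ring $k[\sigma \cap \zz^2]$ is a finite module over $k[\chi^{\gamma_0}, \chi^{\gamma_1}]$, hence so is its submodule $k[\Gamma]$. Therefore $\Gamma$ is finitely generated, and $\delta$ is a monomial semidegree.
\end{proof}

\section{Compactifications associated with monomial semidegrees} \label{spreadection}

\setcounter{thm}{-1}
\begin{notation}
In this section $A := k[u_1, \ldots, u_d]$ with $d \geq 0$, and $K$ is its field of fractions. Let $B \supsetneq K$ be a normal domain with a monomial semidegree $\delta$ with semigroup $\Gamma \subseteq \zz^r$. Let $f_1, \ldots, f_l \in B$ be any elements with $\lc(f_i) = 1$ such that the $\delta(f_i)$ are non-zero and generate $\Gamma$.
\end{notation}

The leading parts of the relations among the $f_i$ have constant coefficients. We exploit this by rescaling the $f_i$ until the remaining coefficients lie in $A$.

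\begin{thm} \label{spread-thm}
There are $g_i \in K^*f_i$, $1 \leq i \leq l$, such that $R := A[g_1, \ldots, g_l]$ has the following properties.
\begin{enumerate}
\item \label{free-assertion} $R$ is a free $A$-module and $R \otimes_A K = B$. For each prime ideal $\mathfrak{p}$ of $A$, the ring $R/\mathfrak{p}R$ has a filtration with associated graded ring $(A/\mathfrak{p})[\Gamma]$. In particular it is a domain.
\item \label{normal-assertion} $R$ is normal and $\cl(R) \cong \cl(B)$.
\item \label{compact-assertion} $\spec R$ is open in a normal projective variety $Y$, and the complement is the irreducible support of an ample Cartier divisor $H_Y$. In particular $\cl(Y)_\qq/\qq H_Y \cong \cl(B)_\qq$.
\item \label{fibre-assertion} For each $c \in k^d$, the closure $T_c \subseteq Y$ of the fibre of $\spec R \to \aff^d$ over $c$ is set-theoretically the intersection of $d$ effective divisors linearly equivalent to positive multiples of $H_Y$. Its set of points at infinity is a subvariety $Z \cong \proj k[\Gamma]$ which does not depend on $c$.
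\item \label{zero-assertion} The closure in $Y$ of $\{g_i = 0\} \subseteq \spec R$ meets $Z$ only at zeros of $\chi^{\delta(f_i)}$.
\end{enumerate}
\end{thm}

\begin{proof}
We use multi-index notation. For each $\gamma \in \Gamma$ pick $\alpha(\gamma) \in \zz_{\geq 0}^l$ with $\delta(f^{\alpha(\gamma)}) = \gamma$. These monomials form a $K$-basis of $B$. The kernel $I$ of the map $k[z_1, \ldots, z_l] \to k[\Gamma]$, $z_i \mapsto \chi^{\delta(f_i)}$, is generated by finitely many binomials $z^\alpha - z^\beta$. For each of them, the monomials $f^\alpha$ and $f^\beta$ have the same value $\gamma$ and the same leading coefficient. Hence
\begin{equation} \label{relations}
f^\alpha - f^\beta = \sum_{\gamma' < \gamma} b_{\gamma'} f^{\alpha(\gamma')}, \qquad b_{\gamma'} \in K.
\end{equation}
Finitely many lexicographic inequalities can be realized by one linear form. So there is a homomorphism $w: \zz^r \to \zz$ which is positive on $\Gamma \setminus \{0\}$ and satisfies $w(\gamma') < w(\gamma)$ for all pairs which occur in \eqref{relations}. Let $h \in A \setminus \{0\}$ be a common denominator of all the $b_{\gamma'}$, and define
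\[ g_i := h^{w(\delta(f_i))} f_i, \qquad g_\gamma := g^{\alpha(\gamma)}. \]
Then \eqref{relations} becomes
\begin{equation} \label{g-relations}
g^\alpha - g^\beta = \sum_{\gamma'} b_{\gamma'}h^{w(\gamma) - w(\gamma')} g_{\gamma'},
\end{equation}
and the coefficients on the right lie in $A$. Let $N$ be a positive integer greater than all their degrees.

\begin{proclaim} \label{rewrite-claim}
Let $\alpha \in \zz_{\geq 0}^l$ and $\gamma := \delta(g^\alpha)$. Then $g^\alpha - g_\gamma$ is a sum of terms $a g_{\gamma'}$ with $a \in A \setminus \{0\}$ and $\deg a + Nw(\gamma') < Nw(\gamma)$.
\end{proclaim}

\begin{proof}
We use induction on $w(\gamma)$. The ideal $I$ is $\Gamma$-graded. So $z^\alpha - z^{\alpha(\gamma)}$ is a $k$-linear combination of products of a monomial and a generating binomial, each product having $\Gamma$-degree $\gamma$. Substitute $g_i$ for $z_i$ and apply \eqref{g-relations}. This expresses $g^\alpha - g_\gamma$ as a sum of terms $ag^\kappa$ with $a \in A \setminus \{0\}$ and $\deg a + Nw(\delta(g^\kappa)) < Nw(\gamma)$. The inductive hypothesis applies to each $g^\kappa$.
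\end{proof}

By Claim \ref{rewrite-claim} the $g_\gamma$ span $R$ over $A$. They form a $K$-basis of $B$, so $R$ is free and $R \otimes_A K = B$. Moreover, $g_\gamma g_{\gamma'} - g_{\gamma + \gamma'}$ involves only basis elements of smaller $w$-value. So the filtration of $R/\mathfrak{p}R$ by $w$ has graded ring $(A/\mathfrak{p})[\Gamma]$, which proves assertion \ref{free-assertion}. In particular each prime element of $A$ stays prime in $R$, and assertion \ref{normal-assertion} follows from Lemma \ref{nagata}.

Now let $R_j$ be the $k$-span of the elements $ag_\gamma$ with $\deg a + Nw(\gamma) \leq j$. By Claim \ref{rewrite-claim}, this is a ring filtration of $R$ whose graded ring is the domain $k[u_1, \ldots, u_d][\Gamma]$, and the leading form of $g_i$ is $\chi^{\delta(f_i)}$. Set
\[ \tilde R := \bigoplus_{j \geq 0} R_j z^j \subseteq R[z], \qquad Y := \proj \tilde R. \]
Since $\tilde R/(z) = k[u_1, \ldots, u_d][\Gamma]$, the ring $\tilde R$ is finitely generated and $z$ is a prime element. Since $\tilde R[z^{-1}] = R[z,z^{-1}]$, Lemma \ref{nagata} shows that $\tilde R$ is normal. We have $Y \setminus V(z) = \spec R$, and assertion \ref{compact-assertion} holds with $H_Y$ the divisor of a suitable power of $z$.

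The $d$ elements $u_jz - c_jz$ of $\tilde R$ are homogeneous of degree one. Their common zero set is the union of the fibre over $c$ and of $Z := V(z, u_1z, \ldots, u_dz) = \proj k[\Gamma]$. Each of its components has codimension at most $d$ in $Y$, whereas $Z$ has codimension $d+1$. So the zero set is $T_c$, which proves assertion \ref{fibre-assertion}. Finally, the closure of $\{g_i = 0\}$ lies in the zero set of $g_iz^{Nw(\delta(f_i))}$, and this element restricts to $\chi^{\delta(f_i)}$ on $Z$.
\end{proof}

\section{Models with class group of rank one} \label{mainection}

\begin{thm} \label{step-thm}
Let $(X,H) \in \scrA$ with $\rho(X) \geq 2$. Then there is $(Y,H_Y) \in \scrA$ such that $Y$ is birational to $X$ and $\rho(Y) < \rho(X)$.
\end{thm}

\begin{proof}
Take $d, D_i, s_j, r_j, C_i, P$ as in Proposition \ref{two-curves}. Let $t$ be the section which defines $D_1 + D_2$, and $U$ be the affine variety $X \setminus (D_1 \cup D_2)$. Set $A := k[u_1, \ldots, u_d]$ and $K := k(u_1, \ldots, u_d)$. Consider the closed subscheme of $X \times \aff^d$ defined by
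\[ s_j = u_j t^{r_j}, \qquad 1 \leq j \leq d. \]
Its open part $t \neq 0$ is isomorphic to $U$, which makes $\sheaf(U)$ an $A$-algebra. Its intersection with $D_i \times \aff^d$ is $C_i \times \aff^d$. Denote by $S$ its generic fibre over $\aff^d$, and by $S_c$ its fibre over $c \in k^d$.

Along $C_i$, the $d$ equations of a fibre together with a local equation of $D_i$ cut out a smooth curve in a smooth variety of dimension $d+2$. So their differentials are independent, and every fibre is a smooth surface along $C_1 \cup C_2$. The complement of the two curves in $S$ is $\spec B$, where $B := \sheaf(U) \otimes_A K$. Thus $B$ is a non-zero localization of $\sheaf(U)$, and $S$ is a normal projective surface over $K$ with function field $k(X)$.

Since $X \setminus X^\circ$ has codimension at least $3$, the set $U \setminus X^\circ$ does not dominate $\aff^d$. Hence $S$ maps into $X^\circ$. Let $\Delta$ be a divisor on $X$ which is Cartier on $X^\circ$. The restriction of its pullback to the curve $C_i \otimes_k K \subseteq S$ comes from $\Pic(C_i)$, and $\Pic(C_i)_\qq = \qq P$ because $k = \fbar$. So \emph{every such $\Delta$ is torsion at infinity on $S$}. This applies in particular to $D_1$ and $D_2$. By Proposition \ref{two-curves}, all assumptions of Notation \ref{surface-set-up} are therefore satisfied.

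Let $\delta$ be the semidegree on $B$ from Theorem \ref{semidegree-thm}. Pick divisors $\Delta_1, \ldots, \Delta_\rho$ which are Cartier on $X^\circ$ and form a basis of $\cl(X)_\qq$. For each $\Delta_i$, Theorem \ref{semidegree-thm} provides two elements of $B$, one for each edge of $\sigma$. Normalize these $2\rho$ elements so that their leading coefficients are $1$, and complete them to a list $f_1, \ldots, f_l$ whose values are non-zero and generate $\Gamma$. Let $R, Y, H_Y, T_c, Z$ be given by Theorem \ref{spread-thm}. Then $Y$ is birational to $X$. Since $\cl(B)$ is a quotient of $\cl(U) = \cl(X)/\langle D_1, D_2 \rangle$, we get
\[ \rho(Y) = 1 + \dim \cl(B)_\qq \leq \rho(X) - 1. \]

It remains to show that $(Y,H_Y) \in \scrA$. The rings $R$ and $\sheaf(U)$ are finitely generated $A$-algebras with the same localization $B$. So there is a non-zero $h' \in A$ with $R[1/h'] = \sheaf(U)[1/h']$. The spectrum $V$ of this ring is open in both $X$ and $Y$, and we may choose $h'$ so that $V \subseteq X^\circ$. Fix $c \in k^d$ with $h'(c) \neq 0$. The fibre $V_c$ of $V$ over $c$ is an integral surface, and
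\[ S_c = V_c \cup C_1 \cup C_2, \qquad T_c = V_c \cup Z. \]
Thus $S_c$ is an $H$-surface contained in $X^\circ$, and $T_c$ is an $H_Y$-surface.

\begin{proclaim}
$T_c \subseteq Y^\circ$.
\end{proclaim}

\begin{proof}
Every Weil divisor on $V$ is $\qq$-Cartier, so $V_c \subseteq Y^\circ$. Let $y \in Z$ and fix $i$, $1 \leq i \leq \rho$. Let $\gamma_0, \gamma_1$ be the values of the two functions attached to $\Delta_i$. Each element of $\Gamma$ has a positive multiple in the semigroup generated by $\gamma_0$ and $\gamma_1$. Hence $\chi^{\gamma_0}$ and $\chi^{\gamma_1}$ do not both vanish at $y$. Choose the function whose monomial does not vanish at $y$, and let $G_i$ be the divisor on $\spec B$ which comes with it in Theorem \ref{semidegree-thm}. By assertion \ref{zero-assertion} of Theorem \ref{spread-thm}, the closure $\bar G_i$ of $G_i$ in $Y$ misses $y$.

The classes of the $G_i$ span $\cl(B)_\qq$. So $H_Y, \bar G_1, \ldots, \bar G_\rho$ span $\cl(Y)_\qq$, and all of them are Cartier at $y$.
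\end{proof}

\begin{proclaim}
If $\Theta \in \cl(Y)_\qq$ is numerically trivial on $T_c$, then $\Theta = 0$.
\end{proclaim}

\begin{proof}
After taking a multiple, we may assume that $\Theta$ is a divisor which is Cartier on $Y^\circ$, and that it agrees on $V$ with a divisor $\Delta$ on $X$ which is Cartier on $X^\circ$. Let $S'$ be the normalization of the graph of the birational map $S_c \dashrightarrow T_c$, with projections $\phi$ and $\psi$. The line bundle $\phi^*\sheaf(\Delta) \otimes \psi^*\sheaf(-\Theta)$ is trivial on $\phi^{-1}(V_c)$. So it is $\sheaf(\Xi)$ for a Cartier divisor $\Xi$ supported over $C_1 \cup C_2$.

Write $\phi_*\Xi = a_1C_1 + a_2C_2$ and set $\Delta_0 := \Delta - a_1D_1 - a_2D_2$. For every Cartier divisor $N$ on $S_c$ the projection formula gives
\[ \Delta_0|_{S_c} \cdot N = (\phi^*\Delta - \Xi) \cdot \phi^*N = \psi^*\Theta \cdot \phi^*N = 0. \]
In particular $(\Delta_0,H)_H = (\Delta_0,\Delta_0)_H = 0$, so that $\Delta_0 = 0$ in $\cl(X)_\qq$. It follows that $\Theta$ vanishes in $\cl(B)_\qq$, i.e.\ $\Theta \in \qq H_Y$. As $H_Y$ is ample on $T_c$, we get $\Theta = 0$.
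\end{proof}

The two claims and \eqref{hodge} show that $(Y,H_Y) \in \scrA$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
In dimension one take the smooth projective model. In higher dimensions start with Proposition \ref{start}, and apply Theorem \ref{step-thm} until $\rho = 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one-place-thm}]
By Theorem \ref{main-thm} we may assume that $X$ is normal and projective with $\rho(X) = 1$. Let $s_1, \ldots, s_{n-1}$ be general sections of a very ample line bundle $L$. Then $W := V(s_1, \ldots, s_{n-1})$ is a smooth irreducible curve in $X_\sm$. The surface $F := V(s_2, \ldots, s_{n-1})$ is irreducible, and it is smooth outside the finite set $\Sigma := F \cap \sing X$. Pick $P \in W$. Lemma \ref{one-point-lemma} gives a section $s$ of some $L^r$ which vanishes on $W$ only at $P$, such that $F \cap V(s)$ is a smooth curve in $X_\sm$. This curve is ample on $F$, hence connected.

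Consider the projective family over $\aff^{n-1}$ defined in $X \times \aff^{n-1}$ by
\[ s = u_1s_1^r, \qquad s_j = u_js_1, \quad 2 \leq j \leq n-1. \]
Its fibre over the origin is $F \cap V(s)$. By the Jacobian criterion and properness, the family is smooth over a neighbourhood of the origin. So its generic fibre $C$ is a smooth projective geometrically connected curve over $K$. The locus $s_1 = 0$ in the family is supported on $\{P\} \times \aff^{n-1}$, and its complement is $U := X \setminus V(s_1)$. Hence $P$ is a $K$-point of $C$, and $B := \sheaf(C \setminus \{P\})$ is a localization of $\sheaf(U)$. Since $\rho(X) = 1$, the group $\cl(U)$ is torsion. So is its quotient $\cl(B) \cong \Pic^0(C)$, which is the group of $K$-points of the Jacobian. This proves assertion \ref{jacobian-assertion}.

Now apply Theorem \ref{spread-thm} to $B$ and the semidegree of Example \ref{curve-example}. We get a normal variety $\spec R$ with torsion class group, flat over $\aff^{n-1}$. The coordinate ring of each closed fibre has a filtration with graded ring $k[\Gamma]$. So the fibre is an integral curve, and the filtration defines a place at which every non-constant regular function has a pole, with semigroup of pole orders $\Gamma$. If there were a second place at infinity, the Riemann--Roch theorem would give a non-constant regular function with a pole only there. This proves assertion \ref{family-assertion}.
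\end{proof}

\begin{proof}[Proof of Corollary \ref{bsd-cor}]
We use the following known facts (see \cite{tate, kt, ulmer}).
\begin{itemize}
\item The Mordell--Weil rank of an abelian variety over a global function field is at most the order of vanishing of its $L$-function at $s = 1$.
\item Let a smooth projective surface over a finite field be fibred over a curve, with smooth geometrically connected generic fibre. Then the Tate conjecture for the surface is equivalent to BSD for the Jacobian of the generic fibre.
\item The Tate conjecture for such a surface depends only on its function field, and it follows from the conjecture over any finite extension of the ground field.
\end{itemize}

\eqref{rank-zero} $\Rightarrow$ \eqref{tate}: Let $X$ be a geometrically connected smooth projective surface over a finite field. The curve which Theorem \ref{one-place-thm} attaches to $X \otimes \fbar$, its rational point, and the isomorphism of function fields are all defined over $\ff_q(u)$ for some $q$. Let $J$ be the Jacobian. The group $J(\ff_q(u))$ is finitely generated and torsion, hence finite. So BSD holds for $J$ by \eqref{rank-zero}. The Tate conjecture follows for a regular projective model of the curve over $\pp^1_{\ff_q}$, and therefore for $X$.

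\eqref{tate} $\Rightarrow$ \eqref{bsd}: The second fact gives BSD for all Jacobians. Every abelian variety over an infinite field is an isogeny factor of a Jacobian \cite[Theorem 10.1]{milne}. By the first fact, BSD passes to isogeny factors.

The implication \eqref{bsd} $\Rightarrow$ \eqref{rank-zero} is clear.
\end{proof}

\section{The case of complex varieties} \label{complexection}
In this section the ground field is $\cc$. On a K3 surface all intersections of divisors are proportional in $\CH_0$ \cite{bv}, but this fails on other regular surfaces \cite{ogrady}. Mori dream spaces force a weak form of this property.

\begin{prop} \label{obstruction}
Let $S$ be a smooth projective surface which receives a non-constant rational map from a Mori dream space $Y$. Then there is a curve $C \subseteq S$ such that the classes $C \cdot \Delta$, $\Delta \in \Pic(S)$, span a one dimensional subspace of $\CH_0(S)_\qq$.
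\end{prop}

\begin{proof}
Let $R := \bigoplus H^0(Y, \sheaf(\sum m_i\Delta_i))$ be as in Section \ref{backtion}. The group generated by the $\Delta_i$ contains an ample divisor. By \cite[Theorem 1.1]{ekw}, $R$ is then normal with $\cl(R) \cong \cl(Y)/\langle \Delta_1, \ldots, \Delta_\rho \rangle$, which is a torsion group. Grade $R$ by the degree of $\sum m_i\Delta_i$ with respect to an ample class. This grading is non-negative, with $\cc$ in degree zero. So $Y' := \proj R$ is a normal projective variety, and its function field contains $\cc(Y)$. Since $\cl(R)$ is torsion, each prime divisor of $Y'$ is the zero set of one homogeneous element. Hence $\rho(Y') = 1$.

We obtain a non-constant rational map $g: Y' \dashrightarrow S$. Let $H$ be very ample on $Y'$, and $C'$ be a general curve cut out by members of $|H|$. It lies in the smooth locus of $Y'$, it misses the indeterminacy locus of $g$, and its image $C$ is a curve. For each $\Delta \in \Pic(S)$ the class $g^*\Delta|_{C'}$ is a multiple of $H|_{C'}$ in $\Pic(C')_\qq$. By the projection formula, $C \cdot \Delta$ is a rational multiple of $g_*(H|_{C'})$. It is non-zero when $\Delta$ is ample.
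\end{proof}

\begin{proof}[Proof of Theorem \ref{complex-thm}]
Let $\Pi := (\pp^1)^3$, and $H_1, H_2, H_3$ be the classes of the fibres of the three projections. Then $\CH^2(\Pi)_\qq = H^4(\Pi, \qq)$ has the basis $H_1H_2$, $H_1H_3$, $H_2H_3$. Let $\mathcal{S} \to T$ be the family of all smooth surfaces of tridegree $(m,m,m)$. We use the following results.
\begin{itemize}
\item The Noether--Lefschetz theorem (see e.g.\ \cite{rs}): for $m \gg 0$, the Picard group of a very general member is generated by the $H_i$.
\item Nori's connectivity theorem \cite{nori}, \cite[Theorem 8.1]{voisin-hodge}: for $m \gg 0$ and every non-empty Zariski open $T' \subseteq T$, the restriction map $H^4(\Pi \times T', \qq) \to H^4(\mathcal{S}_{T'}, \qq)$ is injective.
\item The spreading principle \cite[Section 3.1]{voisin-chow}: the set of $b \in T$ for which a given $\alpha \in \CH^2(\mathcal{S})_\qq$ vanishes in $\CH_0(\mathcal{S}_b)_\qq$ is a countable union of closed subsets. If it is all of $T$, then $\alpha$ vanishes on $\mathcal{S}_{T'}$ for some non-empty open $T' \subseteq T$.
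\end{itemize}
By the last two results, each non-zero element of $\CH^2(\Pi)_\qq$ has non-zero restriction to a very general member $S$. There are countably many such elements. So $\CH^2(\Pi)_\qq \to \CH_0(S)_\qq$ is injective for very general $S$.

Let $C$ be any curve on $S$. Its class is $a_1H_1 + a_2H_2 + a_3H_3$, and by symmetry we may assume $a_1 \neq 0$. Then
\[ C \cdot H_2 = a_1H_1H_2 + a_3H_2H_3 \qquad \text{and} \qquad C \cdot H_3 = a_1H_1H_3 + a_2H_2H_3 \]
are linearly independent in $\CH_0(S)_\qq$. The first statement of the theorem now follows from Proposition \ref{obstruction}. The second follows by projecting to $S$, which is simply connected by the Lefschetz hyperplane theorem.
\end{proof}

\begin{rem}
Our results do not answer Question \ref{question} for rationally connected complex varieties, or for varieties over $\overline{\qq}$ with vanishing irregularity. Zero-cycles give no obstruction in the first case, and the Bloch--Beilinson conjectures predict that they give none in the second.
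\end{rem}

\section[Appendix]{Appendix - two lemmas on sections of line bundles} \label{appendix}

The first lemma combines the torsion property of $k = \fbar$ with Bertini's theorem.

\begin{lemma} \label{one-point-lemma}
Let $L$ be an ample line bundle on a projective variety $X$ over $k$. Let $W \subseteq X$ be an integral closed curve, $P$ be a smooth point of $W$, and $\Sigma \subseteq X \setminus \{P\}$ be a finite set. Let $F_1, \ldots, F_l \subseteq X$ be smooth locally closed surfaces, each containing a neighbourhood of $P$ in $W$. Then for arbitrarily large $r$ there is a section $s$ of $L^r$ whose only zero on $W \cup \Sigma$ is $P$, such that each $F_i \cap V(s)$ is a smooth curve.
\end{lemma}

\begin{proof}
Let $\mathcal{I}$ be the ideal sheaf of the reduced scheme $W' := W \cup \Sigma$. The line bundle $L|_W \otimes \sheaf_W(-\deg(L|_W)P)$ is torsion. So for all sufficiently divisible $r$ there is a section of $L^r|_{W'}$ whose only zero is $P$. If $r$ is also large, this section lifts to a section $s_0$ on $X$, and $\mathcal{I} \otimes L^r$ is the tensor product of a globally generated sheaf and a very ample line bundle.

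Let $s$ be a general element of the span of $s_0$ and $H^0(X, \mathcal{I} \otimes L^r)$. Its only zero on $W'$ is $P$. This linear system defines an immersion of $X \setminus W'$, so $F_i \cap V(s)$ is smooth of dimension one away from $P$. Near $P$ the scheme $W'$ is a smooth curve in $F_i$. Hence some global section of $\mathcal{I} \otimes L^r$ has non-zero differential on the tangent plane of $F_i$ at $P$, and then so does $s$.
\end{proof}

The second lemma is a special case of the Frobenius argument of Keel \cite{keel}.

\begin{lemma} \label{frobenius-lemma}
Let $S$ be a projective surface over a field of characteristic $p$. Let $L$ be a line bundle and $D$ be an effective Cartier divisor on $S$ such that $L(-D)$ is ample. Let $E_1, \ldots, E_l$ be the reduced irreducible components of $D$, and assume that no three of them have a common point. Let $\sigma_i$ be non-zero sections of $L|_{E_i}$ which take the same values at the points where two components meet. Then for all sufficiently large powers $q$ of $p$ there is a section of $L^q$ on $S$ which restricts to $\sigma_i^q$ on each $E_i$.
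\end{lemma}

\begin{proof}
The bundle $L$ has non-negative degree on each $E_i$, and positive degree on every other curve. So $L$ is nef, and $L^j(-D)$ is ample for all $j \geq 1$. We may therefore replace $L$ and the $\sigma_i$ by their $p$-th powers as often as we like.

On the finite scheme $E_i \cap E_j$ the difference $\sigma_i - \sigma_j$ is nilpotent. So after such replacements the $\sigma_i$ glue to a section on $D_{\mathrm{red}}$. Lift it to sections $t_\alpha$ of $L$ on the members of a finite affine cover of $S$. The differences $t_\alpha - t_\beta$ vanish on $D_{\mathrm{red}}$, and after further replacements they vanish on $D$. Then $t_\alpha^q - t_\beta^q = (t_\alpha - t_\beta)^q$ vanishes on $qD$, so that the $t_\alpha^q$ define a section of $L^q|_{qD}$. The obstruction to extending it to $S$ lies in $H^1(S, L(-D)^{\otimes q})$, which is zero for large $q$ by Serre vanishing.
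\end{proof}

\end{document}
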